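\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\rm(\roman*),itemsep=3pt}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\Ob}{\mathcal O}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Hyperbolicity for the kicked Burgers equation]{Hyperbolicity and the Busemann process for the randomly kicked Burgers equation on the line}
\author{Claude}
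\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the inviscid Burgers equation on the real line with random kicks, the stationary solution with mean velocity $v$ is built from one-sided action minimizers of slope $v$. We prove that for each fixed $v$, almost surely, any two of these minimizers approach each other exponentially fast. This property, called hyperbolicity, has been known on the circle since the work of E, Khanin, Mazel and Sinai, and was left open on the line by Bakhtin. The kick potentials need only be continuous, nonconstant, i.i.d.\ in time and mixing in space, with an exponential moment. The time at which the convergence sets in has a tail that lies between two powers. We also treat all slopes at once. The slopes at which hyperbolicity fails form a dense set of Hausdorff dimension at most $20/21$, and this set carries all the variation of the Busemann process.
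\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}
This paper concerns the long-time behavior of the inviscid Burgers equation on $\R$ driven by random kicks,
\[
\partial_tu+u\,\partial_xu=\sum_{k\in\Z}F_k'(x)\,\delta(t-k).
\]
The Lax--Oleinik formula expresses the solution through paths that minimize a random action. A stationary solution with mean velocity $v$ comes from the minimizers that extend to the infinite past with asymptotic slope $v$. The system is \emph{hyperbolic} if any two of these paths approach each other exponentially fast. This is the continuum counterpart of the coalescence of geodesics in percolation models. We prove it for a general class of kicks.

\subsection{From the circle to the line}
E, Khanin, Mazel and Sinai \cite{EKMS} established hyperbolicity on the circle, and Boritchev and Khanin \cite{BoK} later gave a short proof. On tori of higher dimension it is due to Khanin and Zhang \cite{KZ}, building on \cite{IK}. These arguments depend on compactness of the space.

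On the line, Bakhtin, Cator and Khanin \cite{BCK} treated a forcing concentrated on Poisson points. There, minimizers merge in finite time. Bakhtin \cite{Bak} then treated kicks given by regular potentials, for which merging does not occur. He constructed the stationary solutions from a weak substitute for hyperbolicity: two minimizers of the same slope come close along a subsequence of times. He left exponential convergence open. Bakhtin and Li \cite{BL18,BL19} extended the theory to more general potentials and to positive viscosity. Hyperbolicity is also part of the conjectural picture of Bakhtin and Khanin \cite{BK}. To our knowledge, it was not known for these models that the distance between two minimizers even tends to zero.

\subsection{Increments of the Busemann process}
Our starting point is an idea of Sepp\"al\"ainen and Sorensen \cite{SS}, who derived coalescence in Brownian last-passage percolation from the way Busemann functions depend on the direction. The increment of a Busemann function between two nearby directions is nonnegative and has a small mean. They showed from an explicit formula that the increment is usually zero, and that a zero increment forces geodesics to meet.

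For the Burgers equation there is no such formula, and minimizers need not meet. The mean of the increment is still known exactly. We show that a small increment makes the continuation of one minimizer nearly optimal for the starting point of another. A convexity argument turns this into the statement that neighboring minimizers have nearly equal velocities.

\subsection{Parallel minimizers and obstacles}
Equal velocities are not enough, since in a periodic potential distinct minimizers run parallel forever. The randomness in space enters through \emph{obstacles}. These are places where the potential bends downward, so that a minimizer cannot follow them for long.

Obstacles are used twice. First, a large family of parallel paths cannot avoid them, so neighboring minimizers must be close at most times. Second, between two minimizers run curves whose position at time $k$ does not depend on the $k$th kick. Such a curve meets obstacles at a positive rate. This leaves only exponentially little room between two minimizers that are usually close.

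Several ingredients have precedents. Shear invariance is a standard tool since \cite{BCK,Bak}. Linear perturbations are used to show that minima are nondegenerate in \cite{IK,KZ}. Obstacles play the role of the favorable kicks in \cite{EKMS,BoK}. Our comparison of paths over successive scales is a version of Newman's straightness argument \cite{New}.

\subsection{Relation to lattice models}
Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS23} introduced Busemann measures for the corner growth model and related their support to the failure of coalescence. Theorem~\ref{thm:global} below is a result of that type. Dembin, Elboim and Peled \cite{DEP} proved power-law coalescence bounds in first-passage percolation. Recent advances for general lattice weights include \cite{OAI,JRS26}. In all of these models geodesics join at vertices, so the question of a rate of approach does not arise.

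\subsection{Organization of the paper}
Section~\ref{sec:main} defines the model and states the main theorems. Section~\ref{sec:geom} states the estimates behind them, and Section~\ref{sec:open} lists open problems. The proofs occupy Sections~\ref{sec:pf1} and~\ref{sec:pf2}, with two routine bounds placed in Appendix~\ref{app}. They use no results from the works cited above.

\section{Definitions and main results}\label{sec:main}

\subsection{Notation}
\begin{enumerate}
\item A \emph{path} is a real sequence $\gamma=(\gamma_k)$ indexed by an integer interval. Its steps are $\nabla_k\gamma=\gamma_{k+1}-\gamma_k$. Inequalities, maxima and minima of paths are taken pointwise.
\item A \emph{dyadic} integer is a power of $2$.
\item Constants $C$ depend only on the law of the potential, and may change from line to line. Constants $C_\ve$ may also depend on $\ve$.
\end{enumerate}

\subsection{Minimizers of the kicked action}
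Let $(F_k)_{k\in\Z}$ be independent copies of a random continuous function $F:\R\to\R$. We assume the following throughout.
\begin{enumerate}[label=\rm(A\arabic*)]
\item\label{A1} $F$ is stationary and mixing. That is, for Borel sets $E,E'\subset C(\R)$,
\[
\Pp\bigl(F\in E,\ F(z+\cdot)\in E'\bigr)\to\Pp(F\in E)\,\Pp(F\in E')\quad\text{as }|z|\to\infty .
\]
\item\label{A2} $\Ee\exp\bigl(\alpha\sup_{[0,1]}|F|\bigr)<\infty$ for some $\alpha>0$.
\item\label{A3} $F$ is not almost surely a constant function.
\end{enumerate}
Examples are shot noise made of bounded, compactly supported bumps, as in \cite{Bak}, and continuous stationary Gaussian fields whose covariance is nonzero and vanishes at infinity.

We reverse the time of the Burgers equation, so that paths run forward. The action of a path between times $m<n$ is
\[
A_{m,n}(\gamma)=\sum_{k=m}^{n-1}\Bigl[\tfrac12(\nabla_k\gamma)^2+F_{k+1}(\gamma_{k+1})\Bigr].
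\]
Let $A_{m,n}(x,y)$ be its minimum over paths with $\gamma_m=x$ and $\gamma_n=y$. A path is a \emph{minimizer} if each of its finite segments attains this minimum. A minimizer $(\gamma_k)_{k\ge m}$ is \emph{one-sided}, and it has \emph{slope} $v$ if $\gamma_n/n\to v$.

The next lemma is essentially known for differentiable potentials \cite{Bak,BL18}. We prove it along the way.

\begin{lemma}\label{lem:basic}
Fix $x,y,v\in\R$. The following hold almost surely.
\begin{enumerate}
\item There is a one-sided minimizer $\gamma^{x,v}$ of slope $v$ that starts from $x$ at time $0$. Let $\gamma$ be any one-sided minimizer that starts from $x'$ at time $0$ and has slope $v'$. If $x'\le x$ and $v'\le v$, then $\gamma\le\gamma^{x,v}$. If $x'\ge x$ and $v'\ge v$, then $\gamma\ge\gamma^{x,v}$.
\item The Busemann limit $B^v(x,y)=\lim_n\,[A_{0,n}(x,vn)-A_{0,n}(y,vn)]$ exists along dyadic $n$.
\end{enumerate}
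\end{lemma}

For integers $x<y$, the function $v\mapsto B^v(x,y)$ is nondecreasing on $\Q$, by \eqref{submod} below. The \emph{Busemann measure} $\mu_{x,y}$ is the Lebesgue--Stieltjes measure of $v\mapsto\inf\{B^w(x,y):w\in\Q,\ w>v\}$.

\subsection{Main theorems}

\begin{theorem}\label{thm:hyp}
There are constants $\lambda,C>0$ such that the following hold for each $v\in\R$.
\begin{enumerate}
\item Almost surely, every two one-sided minimizers $\gamma,\gamma'$ of slope $v$, whatever their starting times and positions, satisfy
\begin{equation}\label{hyp}
\limsup_{n\to\infty}\frac1n\log|\gamma_n-\gamma_n'|\le-\lambda .
\end{equation}
\item Let $\tau=\inf\{n\ge1:\gamma^{1,v}_k-\gamma^{0,v}_k\le e^{-\lambda k}\text{ for all }k\ge n\}$. Then for all $n\ge1$,
\[
C^{-1}n^{-7/9}\le\Pp(\tau>n)\le Cn^{-1/20}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) answers the question left open in \cite{Bak}. Part (ii) shows that the waiting time for the contraction has infinite mean. Some assumption like \ref{A1} is needed: if $F$ has period $1$, then $\gamma+1$ is a minimizer whenever $\gamma$ is.
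\end{remark}

The second theorem concerns all slopes simultaneously. Let $\Theta$ be the random set of $v$ for which \eqref{hyp} fails for some two one-sided minimizers of slope $v$. Let $\Theta_0\subset\Theta$ be the set of $v$ for which there are two one-sided minimizers of slope $v$ whose distance is bounded below by a positive constant on a set of times of positive lower density.

\begin{theorem}\label{thm:global}
The following hold on one event of probability one.
\begin{enumerate}
\item The Hausdorff dimension of $\Theta$ is at most $20/21$.
\item For all integers $x<y$, the measure $\mu_{x,y}$ is carried by $\Theta_0$. In particular, it is singular with respect to Lebesgue measure.
\item The set $\Theta_0$ is dense in $\R$.
\end{enumerate}
\end{theorem}

\begin{remark}
By part (iii), the null set in Theorem~\ref{thm:hyp}(i) must depend on $v$. In Brownian last-passage percolation the exceptional set is countable and the Busemann process moves only by jumps \cite{SS}. We do not prove these stronger statements here.
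\end{remark}

\section{The Busemann process and the geometry of minimizers}\label{sec:geom}

\subsection{Minimizers with a free end}
The proofs work with finite paths whose last point is free. For $0\le k\le N$ set
\[
U^{N,v}_k(z)=\min\{A_{k,N}(\gamma)-v\gamma_N:\gamma_k=z\},
\]
where $A_{N,N}=0$. This function depends only on $F_{k+1},\dots,F_N$. Let $\Gamma^{N,x,v}$ be the path that attains $U_0^{N,v}(x)$.

\begin{lemma}\label{lem:free}
Fix $x\le y$ and $v\le v'$.
\begin{enumerate}
\item Almost surely, $\Gamma^{N,x,v}$ is unique and $\Gamma^{N,x,v}\le\Gamma^{N,y,v'}$.
\item For $t\ge1$ and $W>0$,
\[
\Pp\bigl(|\Gamma^{N,x,0}_t-x|>W\text{ for some dyadic }N\ge t\bigr)\le Ct^{7/9}/W .
\]
\item Almost surely, as $N\to\infty$ through dyadic integers, $\Gamma^{N,x,v}_k\to\gamma_k^{x,v}$ for each $k$, and $U_0^{N,v}(x)-U_0^{N,v}(y)\to B^v(x,y)$.
\item $\Ee[\gamma_k^{x,v'}-\gamma_k^{x,v}]\le k(v'-v)$ and $\Ee[B^{v'}(0,1)-B^v(0,1)]\le v'-v$.
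\end{enumerate}
\end{lemma}

The next statement is what we obtain from the smallness of Busemann increments. Minimizers from a long interval move in parallel over a short stretch of time.

\begin{proposition}\label{prop:parallel}
Let $\ve>0$ and $t\ge2$. Put $m=\lceil\log^2t\rceil$ and $\Lambda=\lceil t^{1/18}\rceil$. Let $N\ge t+m$ be dyadic, and write $\Gamma^j=\Gamma^{N,j,0}$. With probability at least $1-C_\ve\,m\,t^{-1/18}$, every $j\in\{0,\dots,\Lambda\}$ satisfies
\[
\Gamma^j_t,\ \Gamma^j_{t+m}\in[-t,t]\qquad\text{and}\qquad\sum_{k=t}^{t+m-1}|\nabla_k\Gamma^j-\nabla_k\Gamma^0|\le\ve .
\]
\end{proposition}

\subsection{Obstacles and contraction}\label{sec:obst}

\begin{lemma}\label{lem:obstacle}
There are a Borel set $\Ob\subset C(\R)$ with $p:=\Pp(F\in\Ob)>0$, a number $r>0$ and an integer $\ell\ge1$ with the following property. Call $(k,z)$ an \emph{obstacle} if $F_k(z+\cdot)\in\Ob$. If $(k,z_k)$ is an obstacle for each $k=s+1,\dots,s+\ell$, then no minimizer on $[s,s+\ell+1]$ satisfies $|\gamma_k-z_k|\le r$ for all these $k$.
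\end{lemma}

We fix $\Ob,p,r,\ell$ from now on. The first use of obstacles excludes parallel motion at a distance.

\begin{proposition}\label{prop:approach}
For $\ve>0$, $v\in\R$ and $t\ge1$, we have $\Pp(\gamma^{1,v}_t-\gamma^{0,v}_t\ge\ve)\le C_\ve\,t^{-1/20}$.
\end{proposition}

\begin{definition}
Let $\beta=p^\ell/(2\ell)$. Two paths $\gamma\le\gamma'$ are \emph{$t$-close} if fewer than $\beta t$ of the times $k\in\{1,\dots,t\}$ satisfy $\gamma_k'-\gamma_k\ge r$.
\end{definition}

The set of $t$-close pairs is open under pointwise convergence. The second use of obstacles shows that $t$-close minimizers are exponentially close, and that the Busemann increment between them is exponentially small.

\begin{proposition}\label{prop:exp}
There is $\lambda>0$ such that for all $t\ge1$ and $v<v'$,
\begin{align}
\Ee\bigl[\gamma^{1,v}_t-\gamma^{0,v}_t\,;\ \gamma^{0,v},\gamma^{1,v}\text{ are $t$-close}\bigr]&\le Ce^{-4\lambda t},\label{exp1}\\
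\Ee\bigl[B^{v'}(0,1)-B^v(0,1)\,;\ \gamma^{0,v},\gamma^{1,v'}\text{ are $t$-close}\bigr]&\le C(v'-v)e^{-4\lambda t}.\label{exp2}
\end{align}
\end{proposition}

\section{Open problems}\label{sec:open}
\begin{enumerate}
\item The exponents in Theorem~\ref{thm:hyp}(ii) come from the method. KPZ scaling predicts that $\Pp(\tau>n)$ has order $n^{-2/3}$. Prove this.
\item Is $\Theta$ countable, and are the Busemann measures purely atomic?
\item Extend Theorem~\ref{thm:hyp} to forcing that is white in time, and to kinetic energies that are not quadratic.
\item Does hyperbolicity hold in $\R^d$ for $d\ge2$? We use the order of the line both to bound Busemann increments and to construct separating curves.
\end{enumerate}

\section{Proofs of Lemmas~\ref{lem:basic} and~\ref{lem:free} and Proposition~\ref{prop:parallel}}\label{sec:pf1}

Lemma~\ref{lem:var} shows that all the minima below are attained and integrable.

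\subsection{Crossings and shears}
Since $(x,y)\mapsto(y-x)^2$ is submodular, any two paths satisfy
\begin{equation}\label{submod}
A_{m,n}(\gamma\wedge\gamma')+A_{m,n}(\gamma\vee\gamma')\le A_{m,n}(\gamma)+A_{m,n}(\gamma').
\end{equation}
This gives a \emph{comparison principle}. Suppose that $\gamma$ is a minimizer on $[m,n]$, that $\gamma'$ is the only minimizer between its endpoints, and that $\gamma\le\gamma'$ at times $m$ and $n$. Then $\gamma\vee\gamma'$ is a minimizer with the same endpoints as $\gamma'$, so $\gamma\le\gamma'$ throughout. The same holds with the inequalities reversed.

Next, fix real numbers $x,b_0,b_1,\dots$ and put $s_k=x+b_0+\dots+b_{k-1}$. Let $\wt\gamma_k=\gamma_k-s_k$, and let $\wt A$ be the action for the potentials $\wt F_k=F_k(s_k+\cdot)$. Then
\begin{equation}\label{shear}
A_{0,n}(\gamma)-\sum_{k<n}b_k\nabla_k\gamma=\wt A_{0,n}(\wt\gamma)-\frac12\sum_{k<n}b_k^2 .
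\end{equation}
The sequence $(\wt F_k)$ has the same law as $(F_k)$. Taking all $b_k$ equal to $v$ reduces any statement about one fixed slope and starting point to the case $v=x=0$. It also gives
\[
\Ee A_{0,n}(x,u)=\Ee A_{0,n}(0,0)+\frac{(u-x)^2}{2n}.
\]

For $x\le y$, the prelimit of the Busemann process is
\[
H_n^{x,y}(u)=A_{0,n}(x,u)-A_{0,n}(y,u).
\]
By \eqref{submod} it is nondecreasing in $u$, and by the last formula
\begin{equation}\label{mean}
\Ee\bigl[H_n^{x,y}(u')-H_n^{x,y}(u)\bigr]=\frac{(y-x)(u'-u)}n .
\end{equation}

Finally we perturb a single step. Fix $0\le k<N$ and $b>0$. Let $\psi=U_0^{N,0}(0)$, and let $\psi_\pm$ be the minimum of $A_{0,N}(\gamma)\mp b\nabla_k\gamma$ over paths with $\gamma_0=0$. Put $Y_k=2\psi-\psi_+-\psi_-$. By \eqref{shear}, $\Ee Y_k=b^2$. Suppose that $\gamma$ and $\gamma'$ start from $0$, with $A_{0,N}(\gamma)=\psi$ and $A_{0,N}(\gamma')\le\psi+D$. Use one of these paths as a competitor for $\psi_+$ and the other for $\psi_-$, in both orders. This gives
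\begin{equation}\label{step}
b\,|\nabla_k\gamma'-\nabla_k\gamma|\le D+Y_k .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:free}{\rm(i)}]
By \eqref{step} with $D=0$, the $k$th steps of any two paths that attain $\psi$ differ by at most $Y_k/b$. This bound has mean $b$, and $b>0$ is arbitrary. Uniqueness follows.

Let $\Gamma=\Gamma^{N,x,v}$ and $\Gamma'=\Gamma^{N,y,v'}$. Replace $(\Gamma,\Gamma')$ by $(\Gamma\wedge\Gamma',\Gamma\vee\Gamma')$. The starting points do not change, and by \eqref{submod} and $v\le v'$ the sum of the two minimized quantities does not increase. Uniqueness gives $\Gamma\le\Gamma'$.
\end{proof}

\subsection{Barriers}

\begin{lemma}\label{lem:loc}
The path $\Gamma=\Gamma^{n,0,0}$ satisfies $\Ee|\Gamma_k|\le Cn^{7/9}$ for all $k\le n$, and $\Ee\max_k|\Gamma_k|\le Cn^{19/20}$.
\end{lemma}

\begin{proof}
Let $b=n^{-1/4}$ and $\psi=U_0^{n,0}(0)$. Let $\phi_\pm$ be the minimum of $A_{0,n}(\gamma)\mp b\gamma_k$ over paths from $0$. Then $\pm b\Gamma_k\le\psi-\phi_\pm$. By \eqref{shear}, $\phi_\pm$ has the law of $\psi-kb^2/2$. Hence
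\[
b\,\Ee|\Gamma_k|\le nb^2+4\sqrt{\Var\psi},
\]
and Lemma~\ref{lem:var} gives $\Ee|\Gamma_k|\le Cn^{3/4}\log(2n)\le Cn^{7/9}$.

For the maximum, apply this bound at the multiples of $\lceil n^{8/9}\rceil$. Between these times use the Cauchy--Schwarz inequality and the bound on $\sum(\nabla_k\Gamma)^2$ from Lemma~\ref{lem:var}. The result is $Cn^{8/9}+Cn^{17/18}\log(2n)$.
\end{proof}

\begin{lemma}\label{lem:barrier}
Let $n$ be dyadic and $\delta>0$. Outside an event of probability $Cn^{-2/9}/\delta$, the following paths lie weakly below $\Gamma^{n,0,2\delta}$ on $[0,n]$:
\begin{enumerate}
\item the paths $\Gamma^{N,0,0}$ for all dyadic $N\ge n$;
\item all one-sided minimizers that have slope at most $0$ and start from some $x'\le0$ at time $0$.
\end{enumerate}
The mirror statement holds for $\Gamma^{n,0,-2\delta}$.
\end{lemma}

\begin{proof}
For $j\ge0$ put $n_j=2^jn$, $v_j=\delta(1+2^{-j/9})$ and $G^j=\Gamma^{n_j,0,v_j}$. By \eqref{shear} and Lemma~\ref{lem:loc},
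\[
\Pp\bigl(G^{j+1}_{n_j}>G^j_{n_j}\bigr)\le\frac{Cn_j^{7/9}}{(v_j-v_{j+1})n_j}\le\frac{Cn^{-2/9}2^{-j/9}}\delta .
\]
Suppose that none of these events occurs. The comparison principle gives $G^{j+1}\le G^j$ on $[0,n_j]$ for all $j$. So every $G^j$ lies below $G^0=\Gamma^{n,0,2\delta}$ on $[0,n]$.

Lemma~\ref{lem:free}(i) gives $\Gamma^{n_j,0,0}\le G^j$, which proves (i). By Lemma~\ref{lem:loc} and the Borel--Cantelli lemma, $G^j_{n_j}/n_j\to\delta$ almost surely. A path as in (ii) is therefore below $G^j$ at time $n_j$ for large $j$, and hence on all of $[0,n_j]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:basic} and of Lemma~\ref{lem:free}{\rm(ii)--(iv)}]
For Lemma~\ref{lem:free}(ii), take $x=0$. Apply Lemma~\ref{lem:barrier} with the dyadic $n\in[t,2t)$ and $\delta=W/(4t)$. By Lemma~\ref{lem:loc}, each barrier is within $W/2$ of $\pm W/2$ at time $t$, except with probability $Ct^{7/9}/W$.

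\medskip\noindent\textbf{The paths.} We may take $x=v=0$. For dyadic $n$ let $\delta=n^{-1/9}$ and $G^{n,\pm}=\Gamma^{n,0,\pm2\delta}$. The exceptional probabilities in Lemma~\ref{lem:barrier} are summable over $n$. So are the means $\Ee[G^{n,+}_k-G^{n,-}_k]=4k\delta$ of the nonnegative differences. Hence, almost surely, $\Gamma^{N,0,0}_k$ and $G_k^{n,\pm}$ converge to a common limit $\gamma^{0,0}_k$ for each $k$.

The limit is a minimizer because the potentials are continuous. For large $n$ it lies between $G^{n,-}$ and $G^{n,+}$ on $[0,n]$. The bound on the maximum in Lemma~\ref{lem:loc} and the Borel--Cantelli lemma then show that it has slope $0$. Lemma~\ref{lem:barrier}(ii) gives the two inequalities of Lemma~\ref{lem:basic}(i).

\medskip\noindent\textbf{The Busemann limit.} Take $v=0$ and $x<y$, and write $U_k=U_k^{N,0}$. For $n\le N$ we have $U_0(x)=\min_u[A_{0,n}(x,u)+U_n(u)]$. Using the optimal $u$ for one starting point as a competitor for the other gives
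\begin{equation}\label{sandwich}
H_n^{x,y}(\Gamma_n^{N,x,0})\le U_0(x)-U_0(y)\le H_n^{x,y}(\Gamma_n^{N,y,0}).
\end{equation}
Let $n$ be large and dyadic, and let $W=n^{8/9}$. By Lemma~\ref{lem:free}(ii), outside an event of probability $Cn^{-1/9}$, the interval $[H_n^{x,y}(-W),H_n^{x,y}(W)]$ contains $U_0^{N,0}(x)-U_0^{N,0}(y)$ for every dyadic $N\ge n$. It also contains $H_n^{x,y}(0)$. By \eqref{mean} its mean length is $2(y-x)n^{-1/9}$. Summing over $n$ shows that both sequences converge almost surely to the same limit.

\medskip\noindent\textbf{The means.} By \eqref{shear}, $\Ee[\Gamma^{N,x,v'}_k-\Gamma_k^{N,x,v}]=k(v'-v)$. Fatou's lemma applied to this identity and to \eqref{mean} gives Lemma~\ref{lem:free}(iv).
\end{proof}

\subsection{Parallel motion}

\begin{proof}[Proof of Proposition~\ref{prop:parallel}]
We may assume that $t$ is large. Let $W=t^{5/6}$. Apply Lemma~\ref{lem:free}(ii) to $\Gamma^0$ and $\Gamma^\Lambda$, and use the ordering of the paths. Outside an event of probability $Ct^{-1/18}$, all the points $\Gamma^j_t$ and $\Gamma^j_{t+m}$ lie in $[-W,W]$. Assume that they do, and consider the Busemann increment
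\[
\Delta=H_t^{0,\Lambda}(W)-H_t^{0,\Lambda}(-W).
\]
By \eqref{mean}, $\Ee\Delta=2W\Lambda/t\le Ct^{-1/9}$.

Fix $j$. Go from $0$ at time $0$ to $\Gamma^j_t$ at time $t$ along a minimizer, and then follow $\Gamma^j$. With $U_k=U_k^{N,0}$, the action of this path is
\[
A_{0,t}(0,\Gamma^j_t)+U_t(\Gamma^j_t)=H_t^{0,j}(\Gamma^j_t)+U_0(j).
\]
By \eqref{sandwich}, it exceeds $U_0(0)$ by at most $H_t^{0,j}(\Gamma^j_t)-H_t^{0,j}(\Gamma^0_t)$. This is at most $\Delta$, because $H_t^{0,\Lambda}=H_t^{0,j}+H_t^{j,\Lambda}$ and both terms are nondecreasing.

Now \eqref{step}, with $b=t^{-1/18}$, gives for all $j$ at once
\[
\sum_{k=t}^{t+m-1}|\nabla_k\Gamma^j-\nabla_k\Gamma^0|\le\frac1b\sum_{k=t}^{t+m-1}(\Delta+Y_k).
\]
The right side is nonnegative and has mean at most $Cm\,t^{-1/18}$. Markov's inequality completes the proof.
\end{proof}

\section{Proofs of the results from Section~\ref{sec:obst} and of Theorems~\ref{thm:hyp} and~\ref{thm:global}}\label{sec:pf2}

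\subsection{Obstacles}

\begin{proof}[Proof of Lemma~\ref{lem:obstacle}]
For each $a>0$, the variable $F(a)+F(-a)-2F(0)$ has mean zero. If it vanished almost surely for every $a$, then stationarity and continuity would make $F$ affine. A stationary affine function is constant, which contradicts \ref{A3}. So for some $a$ this variable is negative with positive probability. By continuity there are $\kappa,r>0$ such that the set
\[
\Ob=\{f:\ f(z+a)+f(z-a)-2f(z)\le-\kappa\text{ for all }|z|\le r\}
\]
has positive probability. Choose $\ell>2a^2/\kappa$.

Suppose that $\gamma$ is within $r$ of an obstacle at each of the times $s+1,\dots,s+\ell$. Let $\gamma^\pm$ be obtained by adding $\pm a$ to $\gamma$ at those times. Only the first and last steps change, so on $[s,s+\ell+1]$
\[
A(\gamma^+)+A(\gamma^-)-2A(\gamma)\le2a^2-\ell\kappa<0 .
\]
Thus $\gamma$ is not a minimizer.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approach}]
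We may take $v=0$ and $t$ large. Use the notation of Proposition~\ref{prop:parallel}. Let $\mathcal G$ be the event that the conclusion of that proposition holds with $r/3$ in place of $\ve$, and that the conclusion of Lemma~\ref{lem:steps} holds. Then $\Pp(\mathcal G^c)\le Cm\,t^{-1/18}$. Let $\mathbb L=\frac r3\Z$.

\medskip\noindent\textbf{Step 1: the common shape.} For $t\le k\le t+m$, let $z_k$ be $\Gamma^0_k$ rounded down to $\mathbb L$. On $\mathcal G$ we have $|z_t|\le t+r$, and Lemma~\ref{lem:steps} gives $w\in\mathbb L$ with
\[
|w|\le2t+r\qquad\text{and}\qquad\sum_{k=t}^{t+m-1}|\nabla_kz-w|\le(C_1+r)m .
\]
The number of vectors in $\Z^m$ with $\ell^1$ norm at most $Lm$ is at most $e^{Lm}(\sum_{i\in\Z}e^{-|i|})^m\le e^{(L+1)m}$. So on $\mathcal G$ the sequence $z$ belongs to a deterministic set $\mathcal Z$ with $|\mathcal Z|\le Ct^2e^{C_2m}$. Here $C_2$ depends only on $C_1$ and $r$.

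\medskip\noindent\textbf{Step 2: many translates meet obstacles.} Fix a sequence $z$, a block of $\ell$ consecutive times, and numbers $y_1,\dots,y_M$ at mutual distances at least $R$. Let $E_i$ be the event that $(k,z_k+y_i)$ is an obstacle for every $k$ in the block. Then $\Pp(E_i)=p^\ell$, and
\[
\Pp(E_i\cap E_{i'})=\Pp\bigl(F\in\Ob,\ F(y_{i'}-y_i+\cdot)\in\Ob\bigr)^\ell .
\]
By \ref{A1}, the right side tends to $p^{2\ell}$ as $R\to\infty$, uniformly over $i\ne i'$. By Chebyshev's inequality we can therefore fix $M$ and $R$, depending only on the law of $F$, such that
\begin{equation}\label{block}
\Pp(\text{no $E_i$ occurs})\le e^{-(C_2+1)\ell}.
\end{equation}

\medskip\noindent\textbf{Step 3: a union bound.} Suppose that $\mathcal G$ occurs and that $M$ of the points $\Gamma^j_t$, say for $j=j_1,\dots,j_M$, are at mutual distances at least $R+r$. Let $y_i$ be $\Gamma_t^{j_i}-\Gamma^0_t$ rounded down to $\mathbb L$. These numbers lie in $[0,2t]$ and are at mutual distances at least $R$. By the definition of $\mathcal G$,
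\[
|\Gamma^{j_i}_k-z_k-y_i|\le r\qquad\text{for all $i$ and all }t\le k\le t+m .
\]

The times $t+1,\dots,t+m-1$ contain $\lfloor(m-1)/\ell\rfloor$ disjoint blocks of $\ell$ consecutive times. By Lemma~\ref{lem:obstacle}, no $E_i$ occurs in any of them. For fixed $z$ and $y_1,\dots,y_M$, different blocks are independent. So by Step 1 and \eqref{block}, the situation just described has probability at most
\[
(Ct)^{M+2}\,e^{C_2m}\,e^{-(C_2+1)(m-\ell)} .
\]
This is at most $1/t$ for large $t$, because $m\ge\log^2t$.

\medskip\noindent\textbf{Step 4: counting gaps.} The points $\Gamma^j_t$ are ordered. By Step 3, outside an event of probability $Cm\,t^{-1/18}$, at most $C_\ve$ of the indices $0\le j<\Lambda$ satisfy $\Gamma_t^{j+1}-\Gamma^j_t>\ve/2$. All these indices have the same probability of doing so. Hence
\[
\Pp(\Gamma^1_t-\Gamma^0_t>\ve/2)\le C_\ve/\Lambda+Cm\,t^{-1/18}\le C_\ve\,t^{-1/20}.
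\]
The bound is uniform in $N$. Let $N\to\infty$ and use Lemma~\ref{lem:free}(iii).
\end{proof}

\subsection{Separating curves}
Fix $t\ge1$. Divide the times $1,\dots,t-1$ into $\lfloor(t-1)/\ell\rfloor$ blocks of $\ell$ consecutive times and a remainder. A path $\chi$ is \emph{obstructed} in a block if $(k,\chi_k)$ is an obstacle for every $k$ in that block. It is \emph{clear} if it is obstructed in fewer than $\beta t$ blocks.

Suppose that $\gamma\le\chi\le\gamma'$ on $[0,t]$ and that $\gamma$ is a minimizer. By Lemma~\ref{lem:obstacle}, every block in which $\chi$ is obstructed contains a time with $\gamma'_k-\gamma_k\ge r$. Therefore
\begin{equation}\label{clear}
\text{a path that lies between two $t$-close minimizers is clear.}
\end{equation}

\begin{lemma}\label{lem:curves}
There is $\lambda>0$ with the following property. Let $\rho>0$, and let $(\chi_k(a))_{0\le k\le t}$, $a\in\R$, be a jointly measurable family of random paths such that
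\begin{enumerate}
\item $\chi_k(a)$ is a function of $(F_j)_{j>k}$;
\item replacing every $F_j$ by $F_j(s+\cdot)$ replaces $\chi_k(a)$ by $\chi_k(a+\rho s)-s$.
\end{enumerate}
Then the Lebesgue measure of $\{a:\chi_0(a)\in[0,1]\text{ and }\chi(a)\text{ is clear}\}$ has mean at most $C\rho\,e^{-4\lambda t}$.
\end{lemma}

\begin{proof}
By (ii) and stationarity, the mean equals
\[
\int_\R\Pp\bigl(\chi_0(0)+a/\rho\in[0,1],\ \chi(0)\text{ is clear}\bigr)\,da=\rho\,\Pp(\chi(0)\text{ is clear}).
\]
Let $I_k$ be the indicator that $(k,\chi_k(0))$ is an obstacle. It is a function of $(F_j)_{j\ge k}$. Conditionally on $(F_j)_{j>k}$, the point $\chi_k(0)$ is fixed and $F_k$ is stationary, so $I_k=1$ with probability $p$. Thus the $I_k$ are i.i.d. The number of obstructed blocks is binomial with mean $p^\ell\lfloor(t-1)/\ell\rfloor=2\beta t+O(1)$. Hoeffding's inequality gives the bound.
\end{proof}

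\begin{proof}[Proof of Proposition~\ref{prop:exp}]
Fix a dyadic $N\ge t$. We prove both bounds for the paths with a free end at time $N$. They then pass to the limit by Lemma~\ref{lem:free}(iii) and Fatou's lemma, because $t$-closeness is an open condition.

\medskip\noindent\textbf{The bound \eqref{exp1}.} Take $v=0$. Let $\Phi_k(z)$ be the smallest minimum point of
\[
y\longmapsto\tfrac12(y-z)^2+F_{k+1}(y)+U_{k+1}^{N,0}(y).
\]
The map $\Phi_k$ is nondecreasing and depends only on $(F_j)_{j>k}$. Let $\Phi_{k,t}=\Phi_{t-1}\circ\dots\circ\Phi_k$, with $\Phi_{t,t}$ the identity, and define
\[
\chi_k(a)=\sup\{z:\Phi_{k,t}(z)\le a\}.
\]
This is finite, since $\Phi_{k,t}$ is monotone and $\Phi_{k,t}(z)-z$ is stationary. The hypotheses of Lemma~\ref{lem:curves} hold with $\rho=1$.

Write $\Gamma^x=\Gamma^{N,x,0}$ for $x=0,1$. By uniqueness, $\Phi_{k,t}(\Gamma^x_k)=\Gamma^x_t$. So for $a\in[\Gamma^0_t,\Gamma^1_t)$ we have $\Gamma^0\le\chi(a)\le\Gamma^1$ on $[0,t]$. In particular $\chi_0(a)\in[0,1]$. If the two paths are $t$-close, then by \eqref{clear} the whole interval $[\Gamma^0_t,\Gamma^1_t)$ lies in the set considered in Lemma~\ref{lem:curves}. This gives \eqref{exp1}.

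\medskip\noindent\textbf{The bound \eqref{exp2}.} Let $X_k=U_k^{N,v}-U_k^{N,v'}$ and $\rho=v'-v$. By \eqref{submod}, $X_k$ is nondecreasing. Replacing every $F_j$ by $F_j(s+\cdot)$ replaces $X_k(z)$ by $X_k(z+s)-\rho s$. So the curves
\[
\chi_k(a)=\sup\{z:X_k(z)\le a\}
\]
are finite and satisfy the hypotheses of Lemma~\ref{lem:curves}.

Let $\Gamma=\Gamma^{N,0,v}$ and $\Gamma'=\Gamma^{N,1,v'}$. Along $\Gamma$,
\[
U_0^{N,v}(0)=A_{0,k}(\Gamma)+U_k^{N,v}(\Gamma_k)\qquad\text{and}\qquad U_0^{N,v'}(0)\le A_{0,k}(\Gamma)+U_k^{N,v'}(\Gamma_k).
\]
Hence $X_k(\Gamma_k)\le X_0(0)$. In the same way $X_k(\Gamma'_k)\ge X_0(1)$. So $\Gamma\le\chi(a)\le\Gamma'$ for every $a\in[X_0(0),X_0(1))$. By \eqref{clear} and Lemma~\ref{lem:curves},
\[
\Ee\bigl[X_0(1)-X_0(0)\,;\ \Gamma,\Gamma'\text{ are $t$-close}\bigr]\le C\rho\,e^{-4\lambda t}.
\]
Finally, $X_0(1)-X_0(0)\to B^{v'}(0,1)-B^v(0,1)$ as $N\to\infty$.
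\end{proof}

\subsection{Proofs of Theorems~\ref{thm:hyp} and~\ref{thm:global}}
Let $\lambda$ be as in Proposition~\ref{prop:exp}. Both proofs use the following estimate. For an integer $T\ge1$ and $0\le v'-v\le T^{-21/20}$,
\begin{equation}\label{coarse}
\Pp\bigl(\gamma^{0,v},\gamma^{1,v'}\text{ fail to be $t$-close for some }t\in[T,2T]\bigr)\le CT^{-1/20}.
\end{equation}
Indeed, for $k\le2T$, Proposition~\ref{prop:approach} and Lemma~\ref{lem:free}(iv) give
\[
\Pp(\gamma_k^{1,v'}-\gamma_k^{0,v}\ge r)\le Ck^{-1/20}+2k(v'-v)/r\le Ck^{-1/20}.
\]
So the expected number of times $k\le2T$ at which the distance is at least $r$ is at most $CT^{19/20}$. The event in \eqref{coarse} requires at least $\beta T$ such times.

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Sum \eqref{coarse} with $v'=v$ over $T=n,2n,4n,\dots$. Outside an event of probability $Cn^{-1/20}$, the paths $\gamma^{0,v}$ and $\gamma^{1,v}$ are $t$-close for all $t\ge n$. By \eqref{exp1}, the probability that they are $t$-close and more than $e^{-\lambda t}$ apart at time $t$ is at most $Ce^{-3\lambda t}$. Summing over $t\ge n$ gives the upper bound in (ii).

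For the lower bound take $v=0$ and $L=\lceil Kn^{7/9}\rceil$, with $K$ a large constant. By Lemma~\ref{lem:free}(ii)--(iii), we have $\gamma_n^{L,0}-\gamma_n^{0,0}\ge L/2$ with probability at least $1/2$. On that event one of the $L$ differences $\gamma_n^{j+1,0}-\gamma_n^{j,0}$ is at least $1/2$. By stationarity,
\[
\Pp\bigl(\gamma_n^{1,0}-\gamma_n^{0,0}\ge\tfrac12\bigr)\ge\frac1{2L}.
\]
This gives the lower bound when $e^{-\lambda n}<1/2$. Smaller $n$ are covered by monotonicity, after enlarging $C$.

By (ii) and translation invariance, almost surely, \eqref{hyp} holds for the minimizers of slope $v$ from any two adjacent integers at any integer time. Given two arbitrary one-sided minimizers of slope $v$, restrict them to a common starting time. By Lemma~\ref{lem:basic}(i) they lie between the minimizers from two integers. Summing finitely many distances proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
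We work on the event where Lemma~\ref{lem:basic} holds for all integer starting points and times and all rational slopes. For an interval $I=[v,v']$ with rational endpoints, call $(\gamma^{0,v},\gamma^{1,v'})$ the \emph{outer pair} of $I$. Every one-sided minimizer that starts in $[0,1]$ at time $0$ and has slope in $I$ lies between these two paths.

\medskip\noindent\textbf{Part (i).} By translation and shear invariance and countable unions, it suffices to consider minimizers that start in $[0,1]$ at time $0$ and have slope in $[0,1]$.

For dyadic $T$, divide $[0,1]$ into $\lceil T^{21/20}\rceil$ equal closed intervals, called \emph{coarse}. Such an interval is \emph{bad} if its outer pair fails to be $t$-close for some $t\in[T,2T]$. By \eqref{coarse}, the expected number of bad coarse intervals is at most $CT$.

For each integer $t\in[T,2T)$, divide every coarse interval into $\lceil e^{2\lambda t}\rceil$ equal closed intervals, called \emph{fine}. A fine interval $[v,v']$ is \emph{bad} if either
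\begin{itemize}
\item $\gamma_t^{1,v'}-\gamma_t^{1,v}>e^{-\lambda t}$, or
\item $\gamma^{0,v},\gamma^{1,v}$ are $t$-close and $\gamma_t^{1,v}-\gamma_t^{0,v}>e^{-\lambda t}$.
\end{itemize}
By Lemma~\ref{lem:free}(iv) and \eqref{exp1}, this has probability at most $Cte^{-\lambda t}$. So the expected number of bad fine intervals for this $t$ is at most $Ct^3e^{\lambda t}$.

For $s>20/21$, the sum of $|I|^s$ over all bad intervals of both kinds has mean at most
\[
C\sum_{T\text{ dyadic}}T^{1-21s/20}+C\sum_{t\ge1}t^3e^{(1-2s)\lambda t}<\infty .
\]
Hence, almost surely, the set of slopes that lie in infinitely many bad intervals has Hausdorff dimension at most $20/21$.

Let $w\in[0,1]$ be any other slope. For large $t$ it lies in a fine interval $[v,v']$ that is not bad, inside a coarse interval that is not bad. The paths $\gamma^{0,v},\gamma^{1,v}$ lie between the two paths of the coarse outer pair, so they are $t$-close. Therefore $\gamma_t^{1,v'}-\gamma_t^{0,v}\le2e^{-\lambda t}$. This proves \eqref{hyp} for the minimizers of slope $w$ under consideration.

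\medskip\noindent\textbf{Part (ii).} Since $\mu_{x,y}$ is the sum of the measures $\mu_{j,j+1}$ over $x\le j<y$, it suffices to treat $\mu=\mu_{0,1}$. By Lemma~\ref{lem:free}(iv), almost surely $\mu(\Q)=0$ and $\mu([v,v'])=B^{v'}(0,1)-B^v(0,1)$ for all rational $v<v'$.

For real $w$ define
\[
\gamma^{w-}=\sup_{v\in\Q,\,v<w}\gamma^{0,v}\qquad\text{and}\qquad\gamma^{w+}=\inf_{v\in\Q,\,v>w}\gamma^{1,v}.
\]
These are monotone limits of minimizers, so they are minimizers. Both have slope $w$, because they lie between minimizers with rational slopes on either side of $w$. Let $S_t$ be the set of irrational $w$ for which $\gamma^{w-},\gamma^{w+}$ are $t$-close.

Fix a positive integer $K$, and divide $[-K,K]$ into intervals of length $2^{-i}$. If $w\in S_t\cap[-K,K]$, then the outer pair of the interval containing $w$ is $t$-close for all large $i$. Sum \eqref{exp2} over the intervals and apply Fatou's lemma as $i\to\infty$. This gives
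\[
\Ee\,\mu(S_t\cap[-K,K])\le CKe^{-4\lambda t}.
\]
So almost surely, $\mu$-almost every $w$ lies in only finitely many $S_t$. For such $w$, the times at which $\gamma^{w+}_k-\gamma^{w-}_k\ge r$ have lower density at least $\beta$. Thus $w\in\Theta_0$. Singularity follows from part (i).

\medskip\noindent\textbf{Part (iii).} Fix rational $v<v'$. By \eqref{shear}, the law of $B^v(0,1)-v$ does not depend on $v$. Hence $B^{v'}(0,1)$ and $B^v(0,1)$ have different laws, and $\mu_{0,1}([v,v'])>0$ with positive probability. By \ref{A1}, the sequence $(F_k)$ is mixing, and hence ergodic, under the unit shift in space. So almost surely $\mu_{j,j+1}([v,v'])>0$ for some $j\in\Z$. By part (ii), $[v,v']$ meets $\Theta_0$.
\end{proof}

\appendix
\section{Two estimates on the action}\label{app}

Write $F_k^*(i)=\sup_{[i,i+1]}|F_k|$.

\begin{lemma}\label{lem:var}
Let $n\ge1$. Almost surely, the minima that define $A_{0,n}(x,y)$ and $U_k^{n,v}(z)$ are attained for all values of the arguments. The variables $A_{0,n}(0,0)$ and $\psi=U_0^{n,0}(0)$ are integrable, and $\Var\psi\le Cn\log^2(2n)$. There is a random variable $K\ge0$ with $\Ee K^2\le C\log^2(2n)$ such that every path attaining $\psi$ satisfies $\sum_k(\nabla_k\gamma)^2\le8nK+4$.
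\end{lemma}

\begin{proof}
Let
\[
K=\max_{1\le k\le n}\ \sup_{z\in\R}\bigl(|F_k(z)|-|z|/n^2\bigr).
\]
By \ref{A2} and a union bound over $k$ and over unit intervals, $\Pp(K>s)\le Cn^3e^{-\alpha s}$. This gives the bound on $\Ee K^2$. The potentials are thus continuous and grow at most linearly, so the minima are attained.

Let $\gamma_0=0$ and $Q=\sum_k(\nabla_k\gamma)^2$. Then $|\gamma_k|\le\sqrt{nQ}$, and so
\[
A_{0,n}(\gamma)\ge Q/2-nK-\sqrt Q\ge Q/4-nK-1 .
\]
The constant path has action at most $nK$. This proves integrability. It also shows that a path attaining $\psi$ has $Q\le8nK+4$, and hence $|F_k(\gamma_k)|\le C(K+1)$.

Choose such a path $\gamma$ measurably. Replace $F_k$ by an independent copy $\widehat F_k$. Then $\psi$ increases by at most $\widehat F_k(\gamma_k)-F_k(\gamma_k)$, and $\widehat F_k(\gamma_k)$ has the law of $F(0)$. The Efron--Stein inequality gives
\[
\Var\psi\le\sum_{k=1}^n\Ee\bigl[(\widehat F_k(\gamma_k)-F_k(\gamma_k))_+^2\bigr]\le Cn\log^2(2n).\qedhere
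\]
\end{proof}

\begin{lemma}\label{lem:steps}
There is a constant $C_1$ with the following property. Let $t\ge2$ and $m=\lceil\log^2t\rceil$. With probability at least $1-C/t$, every minimizer $\gamma$ on $[t,t+m]$ with both endpoints in $[-t,t]$ satisfies
\[
\sum_{k=t}^{t+m-1}|\nabla_k\gamma-\bar v|\le C_1m,\qquad\text{where }\bar v=\frac{\gamma_{t+m}-\gamma_t}m .
\]
\end{lemma}

\begin{proof}
Consider the inequality
\begin{equation}\label{animal}
\sum_{k=1}^mF^*_{t+k}(i_k)\le Lm+\sum_{k=1}^m|i_k-i_{k-1}-w|
\end{equation}
for integers $w,i_0,\dots,i_m$. Fix $w$ and $i_0$. By the exponential Chebyshev inequality, the probability that \eqref{animal} fails for some $i_1,\dots,i_m$ is at most
\[
\Bigl(e^{-\alpha L}\,\Ee e^{\alpha F_0^*(0)}\sum_{j\in\Z}e^{-\alpha|j|}\Bigr)^m .
\]
This is at most $e^{-m}$ if the constant $L$ is large. So with probability at least $1-C/t$, \eqref{animal} holds whenever $|w|,|i_0|\le2t$.

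Let $S=\sum_k|\nabla_k\gamma-\bar v|$. Apply \eqref{animal} with $w=\lfloor\bar v\rfloor$ to the integer parts of $\gamma$, and to those of the straight path with the same endpoints. Since $\gamma$ has no more action than the straight path,
\[
\frac{S^2}{2m}\le\frac12\sum_k(\nabla_k\gamma-\bar v)^2\le(2L+4)m+S .
\]
Hence $S\le C_1m$.
\end{proof}

\end{document}
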